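\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{conj}{Conjecture}
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\tr}{{\rm tr}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\rank}{{\rm rank}}
\begin{document}
\title{Infinite Dimensional Classical Groups and Oscillator Representation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\abstract{We determine the admissible unitary dual of $Mp(\infty,\mb R)$ and of the nine other infinite dimensional classical groups of noncompact type and infinite rank. Every irreducible admissible representation of $Mp(\infty,\mb R)$ has a signature $(p,q)$, and those of a given signature correspond bijectively to the irreducible unitary representations of the Cartan motion group of $O(p,q)$. This proves Olshanski's completeness conjecture in the noncompact case. We deduce it from a more general theorem, which classifies all irreducible unitary representations having a vector fixed by the even permutations of all but finitely many coordinates. Each of them occurs in an infinite tensor power of an oscillator representation. As an application, we show that He's description of oscillator matrix coefficients by functions on $U(2n)/O(2n)$ extends to the whole admissible dual of $Mp(\infty,\mb R)$.}

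\section{Introduction}
Many of the explicitly known unitary representations of classical groups are built from the oscillator representation $\omega$ of $Mp(n,\mb R)$. Kashiwara and Vergne decomposed the tensor powers of $\omega$ into highest weight modules (\cite{kv}). In \cite{he}, H. He studied the mixed powers
$$\omega_{p,q}=(\otimes^p\omega)\otimes(\otimes^q\omega^*).$$
He proved that, once the parity of $p$ is fixed, an irreducible genuine tempered representation is weakly contained in exactly one $\omega_{p,q}$ with $p+q=2n+1$. The pair $(p,q)$ is its signature. He also proved that the $K$-finite matrix coefficients of $\omega_{p,q}$, divided by $\Lambda^p\overline{\Lambda}^q$, are algebraic functions on the compactification $U(2n)/O(2n)$ of $Sp(n,\mb R)$. Here $\Lambda$ is the matrix coefficient of the vacuum vector. His paper leaves open how much of the unitary dual can be described in this way.\\
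\\
For a fixed $n$ there are obstructions. The complementary series of $SL(2,\mb R)$ is not weakly contained in any $\omega_{p,q}$, and matrix coefficients may have logarithmic singularities on the compactification (see 5.3). We shall show that both obstructions disappear for $n=\infty$. There the oscillator representation accounts for the entire admissible unitary dual.\\
\\
Let $G$ be the union of the universal coverings $G_n$ of $Sp(n,\mb R)$. Let $K^m$ be the copy of $SU(\infty)$ that acts on the coordinates with index greater than $m$. An irreducible unitary representation of $G$ is {\bf admissible} if it has a nonzero $K^m$-fixed vector for some $m$. This is Olshanski's notion (\cite{ol}), stated so as to allow a twist by a power of the determinant on $U(\infty)$. It is a continuity condition, since the groups $K^m$ shrink to the identity in the strong operator topology. Without some such condition the dual of $G$ is wild.

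\begin{thm}\label{thmA}
Every irreducible admissible representation $\pi$ of $G$ factors through $Mp(\infty,\mb R)$. There is a unique pair $(p,q)$ such that, for all $n$, the restriction of $\pi$ to $Mp(n,\mb R)$ is contained in a multiple of $\omega_{p,q}$. The representations with a given signature $(p,q)$ are in one-to-one correspondence with the irreducible unitary representations of
$$(O(p)\times O(q))\ltimes M_{p\times q}(\mb R).$$
\end{thm}

We prove this for ten series of groups at once. Let $G$ be the union of the simply connected groups $G_n$ with Lie algebras
$$\f{sp}(n,\mb R),\ \f{so}(n,n),\ \f{sp}(n,\mb C),\ \f{so}(2n,\mb C),\ \f{su}(n,n),\ \f{so}^*(4n),\ \f{sp}(n,n)$$
or $\f{sl}(2n,F)$ with $F=\mb R,\mb C,\mb H$. In each series, the dual partners of $G_n$ are the isometry groups $U(V)$ of certain $\epsilon$-Hermitian spaces $V$, and the oscillator representation $\omega_n$ of $G_n$ acts on $L^2(V^n)=L^2(V)^{\otimes n}$. A unit vector $\phi\in L^2(V)$ defines embeddings $\xi\mapsto\xi\otimes\phi$ of $L^2(V^n)$ into $L^2(V^{n+1})$. Let $(\omega_\phi,\mc F_\phi)$ be the resulting representation of $G$ on the completed union. The stabilizer $L_\phi$ of the line $\mb C\phi$ in $U(V)$ is compact and acts on $\mc F_\phi$. For $\tau\in\widehat{L_\phi}$, put
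$$\pi(V,\phi,\tau)={\rm Hom}_{L_\phi}(\tau,\mc F_\phi).$$
We call an irreducible unitary representation of $G$ {\bf exchangeable} if, for some $m$, it has a nonzero vector fixed by the even permutations of the coordinates with index greater than $m$. Admissible representations are exchangeable. Our main result is the following.

\begin{thm}[Classification]\label{thmB}
Each $\pi(V,\phi,\tau)$ is nonzero, irreducible and exchangeable. Every irreducible exchangeable representation of $G$ is equivalent to one of them. Two of them are equivalent if and only if an isometry carries the triple $(V,\mb C\phi,\tau)$ of one to that of the other.
\end{thm}

\begin{thm}[Admissible Dual]\label{thmC}
If $\pi(V,\phi,\tau)$ is admissible, then $\phi$ is a Gaussian. The irreducible admissible representations of $G$ are in one-to-one correspondence with the disjoint union, over the isometry classes of $V$, of the unitary duals of the Cartan motion groups of $U(V)$.
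\end{thm}

Theorem \ref{thmA} is the symplectic case of these two theorems. In that case we also obtain

\begin{thm}\label{thmD}
Let $\pi$ be an irreducible admissible representation of $Mp(\infty,\mb R)$ of signature $(p,q)$. There is a dense subspace of vectors $\xi,\eta$ such that, for every $n$, the function
$$(\pi(g)\xi,\eta)\big/\Lambda(g)^p\overline{\Lambda(g)}^q$$
on $Sp(n,\mb R)$ extends to a real analytic function on $U(2n)/O(2n)$.
\end{thm}

The representations in Theorem \ref{thmC} were constructed by Olshanski, who proved their irreducibility and conjectured that there are no others (\cite{ol}). He classified the admissible representations of the groups of finite real rank, such as $O(p,\infty)$. In infinite rank, spherical representations were classified by Nessonov and Pickrell (\cite{ne1}, \cite{pi}), and Nessonov gave a classification of admissible representations for the complex groups (\cite{ne2}). Okounkov solved the corresponding problem for the infinite symmetric group (\cite{ok}). To our knowledge, the conjecture has remained open for the seven real and quaternionic series, and Theorem \ref{thmB} is new for all ten.\\
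\\
The proof starts from the spectrum of the Siegel unipotent subgroup, as in the theory of rank of Howe and Li (\cite{ho1}, \cite{li}). Our main estimate, Lemma \ref{estimate}, shows that a vector of large rank is moved appreciably by small elementary matrices. So an exchangeable representation has finite rank. We then shift the coordinates, a standard device in Olshanski's theory. The coordinates set free provide a Heisenberg group, to which Howe's argument applies. Finally, the noncommutative de Finetti theorem of St{\o}rmer and Hudson-Moody (\cite{st}, \cite{hm}) produces the vector $\phi$. Our method needs unipotent subgroups, and it says nothing about Olshanski's conjecture for the pairs of compact type.

\section{Infinite Tensor Powers of The Oscillator Representation}
\subsection{Setting}
Fix a real algebra $D$ with an involution $*$, and a sign $\epsilon$, from the following table. In the last row, $F=\mb R,\mb C$ or $\mb H$.
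$$\begin{array}{c|c|r|c|c}
D & * & \epsilon & \f g_n & U(V)\\ \hline
\mb R & \mbox{trivial} & 1 & \f{sp}(n,\mb R) & O(p,q)\\
\mb R & \mbox{trivial} & -1 & \f{so}(n,n) & Sp(k/2,\mb R)\\
\mb C & \mbox{trivial} & 1 & \f{sp}(n,\mb C) & O(k,\mb C)\\
\mb C & \mbox{trivial} & -1 & \f{so}(2n,\mb C) & Sp(k/2,\mb C)\\
\mb C & \mbox{conjugation} & 1 & \f{su}(n,n) & U(p,q)\\
\mb H & \mbox{conjugation} & 1 & \f{so}^*(4n) & Sp(p,q)\\
\mb H & \mbox{conjugation} & -1 & \f{sp}(n,n) & O^*(2k)\\
F\times F^{op} & \mbox{exchange} & 1 & \f{sl}(2n,F) & GL(k,F)
\end{array}$$
For a matrix over $D$, we write $*$ for the adjoint with respect to this involution, $\dagger$ for the ordinary conjugate transpose, and $\tr$ for the real trace. Put
$$J=\begin{pmatrix}0&I_n\\-\epsilon I_n&0\end{pmatrix},\qquad \mathbf G_n=\{g\in GL_{2n}(D)\mid gJg^*=J\}.$$
For $n\geq3$, the derived algebra $\f g_n$ of the Lie algebra of $\mathbf G_n$ is simple. Let $G_n$ be the simply connected group with Lie algebra $\f g_n$, and let $G=\cup G_n$. A unitary representation of $G$ is assumed to be strongly continuous on each $G_n$. If it is irreducible, its space is separable.\\
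\\
We use the following analytic subgroups of $G_n$.
\begin{enumerate}
\item $N_n$ consists of the elements $n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix}$ with $b^*=\epsilon b$.
\item $Q_n$ lies over $\{\diag(a,a^{*-1})\mid a\in SL_n(D)\}$, where $SL_n(D)$ is the group generated by the elementary matrices. We say that $g\in Q_n$ lies over $a$. Then $gn(b)g^{-1}=n(aba^*)$.
\item $R_n\subset Q_n$ lies over the real rotation group $SO(n)$.
\item $K_n$ corresponds to the derived algebra of $\{Y\in\f g_n\mid Y^\dagger=-Y\}$.
\end{enumerate}
We drop the subscript for the union over $n$. A superscript $m$ indicates the copy of this union on the indices greater than $m$. Thus $G^m$ commutes with $G_m$. Let $\Sigma^m$ consist of the elements of $R$ that lie over even permutations fixing $1,\ldots,m$. Since $\pi_1(SO(3))\to\pi_1(SO(n))$ is onto, we have $\Sigma^m\subset R^m\subset K^m$.

\begin{defn}
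An irreducible unitary representation of $G$ is exchangeable if it has a nonzero $\Sigma^m$-fixed vector for some $m$. It is admissible if it has a nonzero $K^m$-fixed vector for some $m$.
\end{defn}

An {\bf $\epsilon$-Hermitian space} is a free right $D$-module $V$ of finite rank $k$, with a nondegenerate sesquilinear form satisfying $\langle y,x\rangle=\epsilon\langle x,y\rangle^*$. There are countably many up to isometry. For $x=(x_1,\ldots,x_n)\in V^n$, let $X(x)=(\langle x_i,x_j\rangle)$ be the Gram matrix. The characters of $N_n$ are
$$\psi_X(b)=\exp(\tfrac i2\tr(bX))\qquad(X^*=\epsilon X).$$

\subsection{The Schr\"odinger Model}
The groups $\mathbf G_n$ and $U(V)$ form a dual pair acting on the symplectic space $V^{2n}$. Since $G_n$ is simply connected, it maps to the metaplectic group. We obtain a representation $\omega_n$ of $G_n$ on $L^2(V^n)$, in which
\begin{equation}\label{model}
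\omega_n(n(b))\xi(x)=\psi_{X(x)}(b)\xi(x),\qquad \omega_n(g)\xi(x)=\xi(xa)
\end{equation}
for $g\in Q_n$ over $a$. The restriction of $\omega_{n+1}$ to $G_n$ is $\omega_n\otimes1$. The action $h\xi(x)=\xi(h^{-1}x)$ of $U(V)$ is unitary and commutes with $\omega_n$. For the symplectic series and $V$ of signature $(p,q)$, we have $\omega_n=\omega_{p,q}$.\\
\\
The second part of the next lemma is a form of Howe's $L^2$ duality in the stable range (\cite{ho1}, \cite{ho2}).

\begin{lem}\label{stable}
The matrix coefficients of $U(V)$ on $L^2(V)$ vanish at infinity. If $n>\max(k,2)$, then every bounded operator on $L^2(V^n)$ that commutes with $U(V)$ belongs to the von Neumann algebra $\omega_n(G_n)''$.
\end{lem}
Proof: If $B$ is a ball in $V$, then $h^{-1}B$ lies in a slab of width $O(\|h\|^{-1})$. So the measure of $B\cap h^{-1}B$ tends to $0$ as $h\to\infty$. The first assertion follows by density.\\
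\\
The tuples that span $V$ form a conull subset of $V^n$, on which $SL_n(D)$ acts transitively. The Gram map makes this set a principal $U(V)$-bundle over a single orbit of characters of $N_n$. By (\ref{model}), the restriction of $\omega_n$ to $Q_nN_n$ is induced from the stabilizer of one such character. By transitivity this stabilizer maps onto $U(V)$, and the inducing representation is the regular representation of $U(V)$ on a fiber. By Mackey's imprimitivity theorem, the commutant of $\omega_n(Q_nN_n)$ is the commutant of that regular representation. It is therefore generated by the action of $U(V)$. Now take commutants. Q.E.D.

\subsection{The Representations $\mc F_\phi$}
Let $\phi\in L^2(V)$ be a unit vector. We regard $L^2(V^n)$ as the subspace $L^2(V^n)\otimes\phi\otimes\phi\otimes\cdots$ of $\mc F_\phi$. Let $P_n$ be the projection onto it. The group $L=L_\phi$ is compact by Lemma \ref{stable}, and it acts on $\phi$ by a character $\chi$. Let $l\in L$ act on $L^2(V^n)$ by $\xi\mapsto\chi(l)^{-n}l\xi$. These actions are compatible, and they define an action on $\mc F_\phi$ that commutes with $G$. Since $L$ acts freely on a conull subset of $V^k$, every $\tau\in\widehat L$ occurs.

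\begin{lem}\label{fixed}
There is a sequence $r_n\in\Sigma^m$, independent of $\phi$, such that $\omega_\phi(r_n)\to P_m$ weakly. In particular, the $\Sigma^m$-fixed vectors in $\mc F_\phi$ form the subspace $L^2(V^m)$.
\end{lem}
Proof: Take the permutation that exchanges $m+i$ and $n+i$ for $1\leq i\leq n-m$. If it is odd, multiply it by a transposition of two indices beyond $2n$. Let $r_n$ lie over the result. Then $(\omega_\phi(r_n)\xi,\eta)=(P_m\xi,\eta)$ for $\xi,\eta\in L^2(V^n)$, as one checks on product vectors. Q.E.D.\\
\\
For the Gaussians that occur in Theorem \ref{thmC}, the following theorem is due to Olshanski.

\begin{thm}[Duality]\label{duality}
The commutant of $\omega_\phi(G)$ is the von Neumann algebra generated by $L_\phi$. If the lines $\mb C\phi$ and $\mb C\phi'$ are not conjugate under $U(V)$, then $\omega_\phi$ and $\omega_{\phi'}$ are disjoint.
\end{thm}
Proof: We may assume $V\neq0$. Let $T:\mc F_\phi\to\mc F_{\phi'}$ be a bounded intertwining operator. By Lemma \ref{fixed}, $T$ restricts to an operator $T_m$ on $L^2(V^m)$. Write $[\xi]$ for the operator $\zeta\mapsto(\zeta,\xi)\xi$.\\
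\\
The bases of $V$ form an open conull subset of $V^k$, on which $U(V)$ acts properly. Choose a continuous function $\eta$ with compact support in this set such that $(\eta,\phi^{\otimes k})\neq0$. For $\xi\in L^2(V^m)$ and $j\geq3$, put
$$\zeta=\xi\otimes\eta\otimes\phi^{\otimes j}\in L^2(V^n),\qquad n=m+k+j.$$
The function $h\mapsto(h\zeta,\zeta)$ has compact support. Hence $F\mapsto\int F(h)h\zeta\,dh$ is a bounded map from $L^2(U(V))$ to $L^2(V^n)$. Its product with its adjoint is
$$A=\int_{U(V)}[h\zeta]\,dh.$$
This operator commutes with $U(V)$, so it lies in $\omega_n(G_n)''$. Therefore $T$ intertwines the operators $A\otimes1$ on $\mc F_\phi$ and $\mc F_{\phi'}$. Compressing by $P_m$, we get
\begin{equation}\label{compress}
T_m\int w(h)c(h)^j\,[h\xi]\,dh=\int w'(h)c'(h)^j\,[h\xi]\,dh\ \,T_m,
\end{equation}
where
$$w(h)=|(h\eta,\phi^{\otimes k})|^2,\qquad c(h)=|(h\phi,\phi)|^2,$$
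$$w'(h)=|(h\eta,\phi'^{\otimes k})|^2,\qquad c'(h)=|(h\phi,\phi')|^2.$$
The boundedness argument, applied to $\eta$ alone, shows that $w$ and $w'$ are integrable.\\
\\
Put $M_j=\int wc^j\,dh$. The function $c$ vanishes at infinity and attains its maximum $1$ exactly on $L$. Also $w(1)>0$. So $M_j^{1/j}\to1$, and the probability measures $M_j^{-1}wc^j\,dh$ concentrate on $L$. They are left $L$-invariant, so they converge to the Haar measure of $L$. Thus the left side of (\ref{compress}), divided by $M_j$, converges to $T_m\int_L[l\xi]\,dl$. As $\xi$ varies, the operators $\int_L[l\xi]\,dl$ span a weakly dense subspace of the commutant of $L$ on $L^2(V^m)$.\\
\\
If the two lines are not conjugate, then $\sup c'<1$. The right side of (\ref{compress}), divided by $M_j$, then tends to $0$. So $T_m=0$ for all $m$, and $T=0$.\\
\\
If $\phi'=\phi$, we find that $T_m$ commutes with the commutant of $L$ on $L^2(V^m)$. So if $B$ is an operator on $\mc F_\phi$ commuting with $L$, then $T$ commutes with every $P_mBP_m$, and hence with $B$. Q.E.D.

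\begin{cor}\label{decomp}
We have $\mc F_\phi=\hat\oplus_{\tau\in\widehat{L_\phi}}\,\tau\otimes\pi(V,\phi,\tau)$. The representations $\pi(V,\phi,\tau)$ are nonzero, irreducible and exchangeable, and they are inequivalent for distinct $\tau$.
\end{cor}
Exchangeability holds because the projections $P_m$ commute with $L_\phi$ and increase to $1$.

\section{Signature of Exchangeable Representations}
\subsection{The $N$-spectrum}
Let $\mc X$ be the space of all infinite matrices $X$ over $D$ with $X^*=\epsilon X$. Write $X_n$ for the upper left $n\times n$ block, and $X_{IJ}$ for the block with rows $I$ and columns $J$. The module $D^n/\ker X_n$ carries a nondegenerate form. It is free, because for $D=F\times F^{op}$ the form puts its two components in duality. Its rank is called the rank of $X_n$. Put $\rank X=\sup_n\rank X_n$. If this is finite, then $D^n/\ker X_n$ is the same $\epsilon$-Hermitian space $V_X$ for all large $n$. Put $\mc X_V=\{X\mid V_X\cong V\}$.\\
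\\
Let $(\pi,H)$ be a unitary representation of $G$ on a separable space. By the spectral theorem and Kolmogorov's extension theorem, there is a projection valued measure $E$ on $\mc X$ with
$$\pi(n(b))=\int\psi_X(b)\,dE(X).$$
Put $\mu_u(B)=\|E(B)u\|^2$ for $u\in H$. If $g\in Q$ lies over $a$, then
\begin{equation}\label{covariance}
\int F(X)\,d\mu_{\pi(g)^{-1}u}(X)=\int F(a^*Xa)\,d\mu_u(X).
\end{equation}
In particular, the class of $E$-null sets is invariant under $X\mapsto a^*Xa$.

\begin{lem}[General Position]\label{generic}
The following statements hold for $E$-almost every $X$.
\begin{enumerate}
\item If $\rank X\geq r$, then $X_{IJ}$ is invertible for all disjoint sets $I,J$ of size $r$.
\item If $\rank X=r<\infty$, then $X_{II}$ is invertible for all sets $I$ of size $r$.
\end{enumerate}
\end{lem}
Proof: Fix $I$ and $J$, with $J=I$ in the second case. Fix $n$ so that $I\cup J$ is a proper subset of $\{1,\ldots,n\}$. Suppose that $X_n$ has rank at least $r$ in the first case, and exactly $r$ in the second. Then there are vectors $u_i\in D^n$, $i\in I\cup J$, such that $(u_i^*X_nu_j)_{i\in I,j\in J}$ is invertible. This is an open condition, and a dense set of such tuples occurs as the corresponding columns of elements of $SL_n(D)$. So $(a^*Xa)_{IJ}$ is invertible for some $a\in SL_n(D)$. By analyticity, it is invertible for Haar almost every $a$. By Fubini's theorem and the invariance of null sets, $X_{IJ}$ is invertible for almost every such $X$. There are countably many choices of $I,J,n$. Q.E.D.

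\subsection{An Estimate on Matrix Coefficients}
For $i\neq j$, let $g_{ij}(s)$ be the one parameter subgroup of $Q$ over the real elementary matrices $1+sE_{ji}$.

\begin{lem}\label{estimate}
For each $s\in(0,\frac12]$ there is an even integer $n$ with the following property. Let $I,J$ be disjoint sets of size $n$. Let $u$ be a unit vector in a unitary representation $\pi$ such that $X_{IJ}$ is invertible $\mu_u$-almost everywhere. Then
$$\frac1{n(n-1)}\sum_{i,j\in I,\ i\neq j}|(\pi(g_{ij}(s))u,u)|\leq\frac9{10}.$$
\end{lem}
Proof: Expand the entries of an invertible $X_{IJ}$ in a real basis of $D$. This gives a real matrix with $n$ linearly independent rows. Select $n/2$ independent columns, always taking the first column not in the span of those already chosen. They form an $n\times\frac n2$ matrix $x$. This selection is unchanged by invertible real row operations. Put
$$\Delta(X)=\det(x^tx),\qquad (t_{ij})=x(x^tx)^{-1}x^t.$$
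Thus $(t_{ij})$ is an orthogonal projection of rank $n/2$.\\
\\
For $a=1\pm sE_{ji}$, the map $X\mapsto a^*Xa$ replaces $x$ by $(1\pm sE_{ij})x$. It multiplies $\Delta$ by
\begin{equation}\label{factor}
\begin{split}
q^\pm_{ij}&=\det\left(1+\begin{pmatrix}0&\pm s\\ \pm s&s^2\end{pmatrix}\begin{pmatrix}t_{ii}&t_{ij}\\t_{ij}&t_{jj}\end{pmatrix}\right)\\
&=(1\pm st_{ij})^2+s^2t_{jj}(1-t_{ii}).
\end{split}
\end{equation}
These numbers lie between $\frac14$ and $3$.\\
\\
Let $g=g_{ij}(s)$ and $A>0$. Put $w=(q^+_{ij})^{-A}$. By the spectral calculus,
$$|(\pi(g)u,u)|\leq\frac12\int w\,d\mu_u+\frac12\int w^{-1}\,d\mu_{\pi(g)u}.$$
Since $w(X)=\Delta(a^*Xa)^{-A}/\Delta(X)^{-A}$ with $a=1+sE_{ji}$, Equation (\ref{covariance}) turns this into
\begin{equation}\label{schur}
|(\pi(g_{ij}(s))u,u)|\leq\frac12\int\big((q^+_{ij})^{-A}+(q^-_{ij})^{-A}\big)\,d\mu_u.
\end{equation}
We now average the integrand over $i\neq j$, for a fixed $X$. We have $0\leq t_{ii}\leq1$ and $\sum t_{ii}=n/2$. So at least $n/3$ indices satisfy $t_{jj}\geq\frac14$, and at least $n/3$ satisfy $1-t_{ii}\geq\frac14$. Hence
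$$t_{jj}(1-t_{ii})\geq\frac1{16}$$
for at least $n^2/9-n$ pairs. Also $\sum t_{ij}^2=n/2$. So, for $0<\delta<1$, at most $n/(2\delta^2)$ pairs have $|t_{ij}|>\delta$. By (\ref{factor}), the average of $(q^\pm_{ij})^{-A}$ is at most
$$\frac89(1-\delta)^{-2A}+\frac19\Big((1-\delta)^2+\frac{s^2}{16}\Big)^{-A}+\frac{C(A,\delta)}n,$$
where $C(A,\delta)$ is independent of $n$ and $X$. Choose $A$ large, then $\delta$ small, then $n$ large. This bound is then less than $\frac9{10}$, and the lemma follows from (\ref{schur}). Q.E.D.\\
\\
The proof applies equally to representations of $G_M$ for any $M>2n$, and $n$ does not depend on $M$.

\subsection{The Signature}
\begin{thm}\label{signature}
Let $\pi$ be an irreducible exchangeable representation of $G$. There is an $\epsilon$-Hermitian space $V$, unique up to isometry, such that $E(\mc X_V)=1$.
\end{thm}
Proof: Let $v\neq0$ be fixed by $\Sigma^m$. The set $\mc X_\infty$ of matrices of infinite rank is $Q$-invariant. So $u=E(\mc X_\infty)v$ is also fixed by $\Sigma^m$. Suppose that $u\neq0$, and normalize it. For distinct $i,j>m$, the elements $g_{ij}(s)$ are all conjugate under $\Sigma^m$. So $(\pi(g_{ij}(s))u,u)$ does not depend on $i$ and $j$. By Lemmas \ref{generic} and \ref{estimate},
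$$|(\pi(g_{m+1,m+2}(s))u,u)|\leq\frac9{10}\qquad(0<s\leq\tfrac12).$$
This contradicts continuity at $s=0$. Hence $u=0$, and $E(\mc X_V)\neq0$ for some $V$.\\
\\
Delete the first $n$ rows and columns of $X$. If $X$ has infinite rank, so does the result. If $X$ has finite rank, then by Lemma \ref{generic} the space $V_X$ is almost always unchanged. So $E(\mc X_V)$ belongs to $\pi(N^n)''$ and commutes with $G_n$. This holds for every $n$. By irreducibility, $E(\mc X_V)=1$. Q.E.D.

\begin{defn}
The space $V$ in Theorem \ref{signature} is the {\bf signature} of $\pi$.
\end{defn}
By (\ref{model}), $\pi$ has signature $V$ whenever its restriction to every $G_n$ is contained in a multiple of the representation $\omega_n$ attached to $V$. In particular, $\pi(V,\phi,\tau)$ has signature $V$.

\section{Classification of Exchangeable Representations}
In this section, $(\pi,H)$ is irreducible and exchangeable. Let $V$ be its signature and let $k$ be the rank of $V$. If $k=0$, then $\pi$ is trivial on $N$, and so it is trivial because $\f g_n$ is simple. We assume $k>0$. Fix a unit vector $v$ that is fixed by $\Sigma^m$, and put
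$$f(g)=(\pi(g)v,v).$$
We shall repeatedly use the following consequence of irreducibility.

\begin{lem}\label{extreme}
Suppose that $f=\int f_\alpha\,d\nu(\alpha)$, where $\nu$ is a probability measure and $f_\alpha$ is a measurable family of continuous positive definite functions with $f_\alpha(1)=1$. Then $f_\alpha=f$ for almost every $\alpha$.
\end{lem}
Proof: For a measurable set $B$, both $\int_Bf_\alpha\,d\nu$ and $f-\int_Bf_\alpha\,d\nu$ are positive definite. By Schur's lemma, $\int_Bf_\alpha\,d\nu=\nu(B)f$. Now evaluate on a countable set that is dense in each $G_n$. Q.E.D.

\subsection{The Shift}
Let $\sigma:G\to G^k$ be the isomorphism that increases every index by $k$.

\begin{lem}\label{shift}
There is a unit vector $v'\in H$ such that $(\pi(\sigma(g))v',v')=f(g)$ for all $g\in G$.
\end{lem}
Proof: For $n\geq m$, let $r_n\in R$ lie over an even permutation that sends $i$ to $i+k$ for all $i\leq n$. Then $r_m^{-1}r_n\in\Sigma^m$. So $v'=\pi(r_n)v$ does not depend on $n$. For $g\in G_n$ we have $\sigma(g)=r_ngr_n^{-1}$. Q.E.D.

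\subsection{The Heisenberg Group}
A density operator is a positive trace class operator of trace $1$. We write ${\rm Tr}$ for the operator trace. The rank computation in the next proof is Howe's (\cite{ho1}; see also \cite{li}).

\begin{thm}\label{density}
There are density operators $\rho_n$ on $L^2(V^n)$ such that $\rho_n$ is the partial trace of $\rho_{n+1}$ over the last factor, and
$$f(g)={\rm Tr}(\rho_n\omega_n(g))\qquad(g\in G_n).$$
\end{thm}
Proof: Put $I=\{1,\ldots,k\}$ and $J=\{k+1,\ldots,k+n\}$. Let $U_n\subset G_{k+n}$ be the unipotent radical of the stabilizer of the span of the first $k$ isotropic basis vectors. It is generated by the $n(b)$ with $b_{JJ}=0$ and by the unipotent elements of $Q_{k+n}$ over $1+c$, where $c$ has entries only in the block $I\times J$. The group $\sigma(G_n)$ normalizes $U_n$. The subgroup $N_k$ is central in $\sigma(G_n)U_n$, and this product contains $N_{k+n}$.\\
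\\
We first describe a model. By (\ref{model}), the restriction of $\omega_{k+n}$ to $\sigma(G_n)U_n$ is a direct integral, over $x\in V^k$, of representations $\varpi_x$ on $L^2(V^n)$. In $\varpi_x$,
\begin{enumerate}
\item $\sigma(g)$ acts by $\omega_n(g)$;
\item $n(b)\in N_{k+n}$ acts by multiplication by the function $y\mapsto\psi_{X(x,y)}(b)$;
\item the element over $1+c$ acts by the translation $y\mapsto y+xc$.
\end{enumerate}
Suppose that $x$ is a basis of $V$ with Gram matrix $\beta$. Then $U_n/\ker\psi_\beta$ is a Heisenberg group, and $\varpi_x|_{U_n}$ is its Schr\"odinger representation.\\
\\
Now decompose $H$ over the spectrum of $N_k$:
$$H=\int^\oplus H_\beta.$$
Discarding countably many null sets, we obtain compatible representations $\pi_\beta$ of all the groups $\sigma(G_n)U_n$ on $H_\beta$. By Theorem \ref{signature} and Lemma \ref{generic}, almost every $\beta$ is the Gram matrix of a basis of $V$. For almost every $\beta$, the spectral measure of each $\pi_\beta|_{N_{k+n}}$ is carried by matrices of rank $k$. Decompose the vector $v'$ of Lemma \ref{shift} and apply Lemma \ref{extreme}. We find one $\beta$ with both of these properties and a unit vector $w\in H_\beta$ such that
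\begin{equation}\label{fiber}
f(g)=(\pi_\beta(\sigma(g))w,w)\qquad(g\in G).
\end{equation}
Fix a basis $x$ of $V$ with Gram matrix $\beta$.\\
\\
By the Stone-von Neumann theorem, $H_\beta\cong L^2(V^n)\otimes\mc K_n$, with $U_n$ acting by $\varpi_x\otimes1$. The operators $\pi_\beta(\sigma(g))$ and $\omega_n(g)\otimes1$ induce the same automorphism of $U_n$. So
$$\pi_\beta(\sigma(g))=\omega_n(g)\otimes\kappa(g)$$
for a unitary representation $\kappa$ of $G_n$. Consequently, the spectral measure of $N_{k+n}$ on $H_\beta$ is the image of a product measure under
$$(y,Y)\mapsto X(x,y)+\diag(0,Y).$$
Here $y\in V^n$, and $Y$ runs over the $N_n$-spectrum of $\kappa$. Write $y=xc$. Congruence by $1-c$ carries this matrix to $\diag(\beta,Y)$, so its rank is $k+\rank Y$. Hence $Y=0$ almost everywhere. Thus $\kappa$ is trivial on $N_n$. Since $G_n$ is connected and $\f g_n$ is simple, $\kappa$ is trivial.\\
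\\
Let $\iota_n(A)=A\otimes1$ for a bounded operator $A$ on $L^2(V^n)$. This is the unique normal homomorphism into the operators on $H_\beta$ that sends $\varpi_x(u)$ to $\pi_\beta(u)$ for $u\in U_n$. By uniqueness, $\iota_{n+1}(A\otimes1)=\iota_n(A)$. We have just shown that $\iota_n(\omega_n(g))=\pi_\beta(\sigma(g))$. Define $\rho_n$ by
$${\rm Tr}(\rho_nA)=(\iota_n(A)w,w).$$
The theorem follows from (\ref{fiber}). Q.E.D.

\subsection{De Finetti's Theorem}
\begin{thm}[Hudson-Moody, \cite{hm}]\label{finetti}
Let $\mc L$ be a separable Hilbert space. For $j\geq1$, let $\gamma_j$ be a positive trace class operator on $\mc L^{\otimes j}$ that commutes with the permutations of the factors. Suppose that $\gamma_j$ is the partial trace of $\gamma_{j+1}$. Then there is a unique finite positive Borel measure $\mu$ on the set of density operators on $\mc L$ such that $\gamma_j=\int\gamma^{\otimes j}\,d\mu(\gamma)$ for all $j$.
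\end{thm}

\begin{thm}\label{embed}
The representation $\pi$ is contained in $\mc F_\phi$ for some unit vector $\phi\in L^2(V)$.
\end{thm}
Proof: We have $f=1$ on $\Sigma^m$. By Theorem \ref{density}, the range of $\rho_{m+j}$ is therefore fixed by the even permutations of the last $j$ factors. So $\rho_{m+j}$ commutes with them. It also commutes with an odd permutation. To see this, multiply the permutation by the transposition of two further factors and take a partial trace.\\
\\
For a bounded operator $A\geq0$ on $L^2(V^m)$, take the partial trace of $(A\otimes1)\rho_{m+j}$ over the first $m$ factors. These operators satisfy the hypotheses of Theorem \ref{finetti}. Let $\mu_A$ be the resulting measure, and put $\mu=\mu_1$. By uniqueness, $\mu_A$ is additive and positively homogeneous in $A$. Moreover $\mu_A(B)\leq{\rm Tr}(\rho_mA)$ for every Borel set $B$. So
$$\mu_A(B)={\rm Tr}(\nu(B)A)$$
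for a measure $\nu$ with values in the positive trace class operators, and ${\rm Tr}\,\nu=\mu$. The trace class is a separable dual space, so it has the Radon-Nikodym property. Hence $d\nu=\varrho(\gamma)\,d\mu$ with density operators $\varrho(\gamma)$, and
$$\rho_{m+j}=\int\varrho(\gamma)\otimes\gamma^{\otimes j}\,d\mu(\gamma).$$
Let $r\in\Sigma^m$ lie over the $3$-cycle on $m+1,m+2,m+3$. Then
$$1=f(r)=\int{\rm Tr}(\gamma^3)\,d\mu(\gamma).$$
So almost every $\gamma$ is a projection $[\phi]$ of rank one. For such $\gamma$, regard $\varrho(\gamma)$ as a density operator on $\mc F_\phi$ supported on $L^2(V^m)$. We obtain
$$f(g)=\int{\rm Tr}(\varrho(\gamma)\omega_\phi(g))\,d\mu(\gamma).$$
By Lemma \ref{extreme}, $f$ equals the integrand for some $\gamma$. Diagonalize $\varrho(\gamma)$ and apply Lemma \ref{extreme} again. We get $f(g)=(\omega_\phi(g)\xi,\xi)$ for a unit vector $\xi\in\mc F_\phi$. So $\pi$ is contained in $\mc F_\phi$. Q.E.D.\\
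\\
{\bf Proof of Theorem \ref{thmB}:} By Theorem \ref{embed} and Cor.~\ref{decomp}, the $\pi(V,\phi,\tau)$ are exactly the irreducible exchangeable representations. An isometry of $V$ carrying $\mb C\phi$ to $\mb C\phi'$ gives an isomorphism $\mc F_\phi\to\mc F_{\phi'}$ that intertwines $G$ and carries $L_\phi$ to $L_{\phi'}$. Conversely, the representation determines $V$ by Theorem \ref{signature}. It then determines the pair $(\mb C\phi,\tau)$ up to $U(V)$ by Theorem \ref{duality}. Q.E.D.

\section{Admissible Representations and Cartan Motion Groups}
\subsection{Gaussians}
A {\bf Gaussian} on $V$ is a nonzero multiple of $e^{-Z(x)}$, where $Z$ is a complex valued quadratic form on the real vector space $V$ with ${\rm Re}\,Z$ positive definite. The Gaussian lines correspond, equivariantly under the symplectic group, to the positive compatible complex structures $\mc J$ on the symplectic space $V^2$ (see \cite{fo}). If $\phi$ corresponds to $\mc J$, then $\phi^{\otimes n}$ corresponds to $\mc J^{\oplus n}$. Let $\Xi_V$ be the set of $\mc J$ such that $\mc J^{\oplus n}$ commutes with $K_n$ for all $n\geq3$. Since $K_n$ is connected and semisimple, this means that $\phi^{\otimes n}$ is fixed by $K_n$.

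\begin{thm}\label{gaussian}
The representation $\pi(V,\phi,\tau)$ is admissible if and only if $\phi$ is a Gaussian whose complex structure lies in $\Xi_V$.
\end{thm}
Proof: For such a Gaussian, $K^m$ fixes the subspace $L^2(V^m)$ of $\mc F_\phi$. So every $\pi(V,\phi,\tau)$ is admissible.\\
\\
Conversely, by Lemma \ref{fixed}, a $K^m$-fixed vector has the form $\xi\otimes\phi\otimes\phi\otimes\cdots$ with $\xi\in L^2(V^m)$. So $\phi^{\otimes n}$ is fixed by $K_n$ for all $n\geq3$. It remains to show that $\phi$ is a Gaussian. The vector $\phi\otimes\phi$ is invariant under $SO(2)$. Let $F$ be the Bargmann transform of $\phi$. It is an entire function, and $F(z)F(z')$ is invariant under rotation of the pair $(z,z')$. In particular,
$$F(z)F(0)=F(z/\sqrt2)F(-z/\sqrt2).$$
So $F(0)\neq0$, and we may normalize $F(0)=1$. The homogeneous part $F_r$ of degree $r$ of $\log F$ satisfies
$$F_r=2^{-r/2}(1+(-1)^r)F_r.$$
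Hence only $F_2$ survives, and $F=e^{F_2}$. The elements of the Fock space of this form are the Bargmann transforms of Gaussians. Q.E.D.

\subsection{Cartan Motion Groups}
Let $K'$ be a maximal compact subgroup of $U(V)$, and let $\f k'\oplus\f p'$ be the Cartan decomposition of its Lie algebra. The Cartan motion group of $U(V)$ is $K'\ltimes\f p'$. The first step of the next proof is part of Howe's structure theory of dual pairs (\cite{ho2}, Section 3).

\begin{lem}\label{tube}
There is a $U(V)$-equivariant diffeomorphism $\Xi_V\cong U(V)\times_{K'}\f p'$.
\end{lem}
Proof: Assume $V\neq0$. Choose a basis of $V$ whose Gram matrix satisfies $\beta^\dagger\beta=1$. Then $V^{2n}$ is the space of $k\times2n$ matrices over $D$. It carries the inner product $\tr(T'^\dagger T)$ and, up to a constant factor, the symplectic form $\tr(T'^*\beta TJ)$. The operator relating the two is
$$T\mapsto\pm\iota(\beta TJ),$$
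where $\iota$ is the automorphism $a\mapsto(a^*)^\dagger$ of $D$, applied to the entries. It is orthogonal and skew. With the appropriate sign it is therefore $\mc J_0^{\oplus n}$ for a positive compatible complex structure $\mc J_0$ on $V^2$.\\
\\
Let $\mc A_n$ be the algebra of right multiplications by $M_{2n}(D)$, and $\mc B$ the algebra of left multiplications by $M_k(D)$. They are mutual commutants. Both are stable under transposition and under conjugation by $\mc J_0$. This conjugation induces the Cartan involution $g\mapsto g^{\dagger-1}$ on $\mathbf G_n$ and on $U(V)$, and we use it to define $K'$.\\
\\
For $n\geq3$, the real span of the image of $K_n$ is the centralizer of $\mc J_0$ in $\mc A_n$. Indeed, in the order of the table in 2.1, both algebras are
$$M_n(\mb C),\ M_n(\mb R)^2,\ M_n(\mb H),\ M_{2n}(\mb R),\ M_n(\mb C)^2,\ M_{2n}(\mb C),\ M_n(\mb H)^2,\ M_{2n}(F).$$
By the double commutant theorem, the commutant of $K_n$ is $\mc B+\mc J_0\mc B$.\\
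\\
Let $\f P$ be the space of symmetric operators on $V^2$ that anticommute with $\mc J_0$. Every positive compatible complex structure is $e^Y\mc J_0e^{-Y}$ for a unique $Y\in\f P$. By uniqueness, it lies in $\Xi_V$ if and only if $Y\in\mc B+\mc J_0\mc B$. The orthogonal projection from all operators onto $\f P$ preserves $\mc B$ and commutes with left multiplication by $\mc J_0$. Also $\f P\cap\mc B=\f p'$. Hence
$$\f P\cap(\mc B+\mc J_0\mc B)=\f p'\oplus\mc J_0\f p'.$$
This sum is orthogonal, because $\mc B$ preserves each summand of $V\oplus V$ while $\mc J_0$ exchanges them.\\
\\
The space $\Xi_V$ is a fixed point set of isometries of the Siegel space. So it is complete, simply connected and nonpositively curved. The orbit $U(V)\mc J_0$ is a complete totally geodesic submanifold, with tangent space $\f p'$ and normal space $\mc J_0\f p'$ at $\mc J_0$. Its normal exponential map is therefore an equivariant diffeomorphism
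$$U(V)\times_{K'}\mc J_0\f p'\to\Xi_V$$
(see \cite{mo}). Finally, $\mc J_0\f p'\cong\f p'$ as representations of $K'$. Q.E.D.\\
\\
{\bf Proof of Theorems \ref{thmC} and \ref{thmA}:} By Theorems \ref{thmB} and \ref{gaussian}, the irreducible admissible representations of signature $V$ are parametrized by the $U(V)$-orbits of pairs $(\mc J,\tau)$. Here $\mc J\in\Xi_V$, and $\tau$ is an irreducible representation of its stabilizer. By Lemma \ref{tube}, these are the $K'$-orbits of pairs $(Y,\tau)$ with $Y\in\f p'$ and $\tau\in\widehat{K'_Y}$. By Mackey's theory, the same data parametrize the unitary dual of $K'\ltimes\f p'$. This proves Theorem \ref{thmC}.\\
\\
In the symplectic series, $K'=O(p)\times O(q)$ and $\f p'=M_{p\times q}(\mb R)$. The restriction of $\mc F_\phi$ to $G_n$ is a multiple of $\omega_{p,q}$, which factors through $Mp(n,\mb R)$. Uniqueness of $(p,q)$ follows from Theorem \ref{signature}. Q.E.D.\\
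\\
Concretely, suppose that $Y\in M_{p\times q}(\mb R)$ has rank $r$, and that its distinct nonzero singular values have multiplicities $d_1,\ldots,d_j$. Then $\tau$ is an irreducible representation of
$$O(d_1)\times\cdots\times O(d_j)\times O(p-r)\times O(q-r).$$
The corresponding representation of $Mp(\infty,\mb R)$ is genuine exactly when $p+q$ is odd.\\
\\
Olshanski also works with the full groups $\mathbf G=\cup\mathbf G_n$, such as $GL(\infty,\mb R)$ and $U(\infty,\infty)$, and with their full maximal compact subgroups. This adds only a twist by a character. To see this, let $\pi$ be irreducible and admissible in that sense. For $d\in\mathbf G_1$, let $d_j$ be its copy at the index $j$. Any two vectors fixed by a tail of the compact subgroup give a matrix coefficient of $\pi(d_j)$ that is constant for large $j$. So $\pi(d_j)$ converges weakly. The limit commutes with $\mathbf G$, so it is a scalar $\Phi(d)$. The function $\Phi$ is continuous, and equals $1$ on the maximal compact subgroup of $\mathbf G_1$. Since $d_1d_j^{-1}$ lies in the image of $G$, we get
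$$\Phi(d^{-1})\pi(d)\in\pi(G)''.$$
The elements $d$ with $\Phi(d^{-1})\neq0$, together with the image of $G$, generate $\mathbf G$. Thus $\pi$ is irreducible under $G$, and this restriction determines $\pi$ up to a character.

\subsection{Functions on $U(2n)/O(2n)$}
We return to the symplectic series. Identify $U(2n)/O(2n)$ with the space of symmetric unitary matrices, and let $\mc H:Sp(n,\mb R)\to U(2n)/O(2n)$ be the compactification used in \cite{he}. We recall the formula in Section 4.1 of that paper. In the Bargmann-Segal model with measure $d\mu(z)=e^{-\|z\|^2/2}dz$, suitably normalized,
\begin{equation}\label{kernel}
(\omega(g)\xi,\eta)=\Lambda(g)\int_{\mb C^{2n}}\exp\big(\tfrac14\overline u^t\mc H(g)\overline u\big)\,\xi(w)\,\overline{\eta(-i\overline z)}\,d\mu(u),
\end{equation}
where $u=(z,w)$.\\
\\
{\bf Proof of Theorem \ref{thmD}:} Realize $\pi$ as the range in $\mc F_\phi$ of a minimal projection of the group algebra of $L_\phi$. Here $\phi$ is a Gaussian. Consider the vectors of the form $P\cdot\phi^{\otimes l}\in L^2(V^l)$, with $P$ a polynomial and $l$ arbitrary. They form a dense subspace of $\mc F_\phi$, which is a union of finite dimensional $L_\phi$-modules. So those that lie in $\pi$ are dense in $\pi$.\\
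\\
On $G_n$, a matrix coefficient of two such vectors is a finite sum of coefficients of $\omega_{p,q}$ between polynomial multiples of $\phi^{\otimes n}$. In the Bargmann-Segal model, the latter are polynomial multiples of $\exp(\frac14z^tAz)$ with $\|A\|<1$. Apply (\ref{kernel}) and its complex conjugate. Each coefficient, divided by $\Lambda^p\overline\Lambda^q$, takes the form
$$\int\exp\big(\tfrac14\overline u^tS\overline u\big)F(u)\,d\mu(u),\qquad S=\mc H(g)^{\oplus p}\oplus\overline{\mc H(g)}^{\oplus q}.$$
The function $F$ is independent of $g$ and satisfies
$$|F(u)|\leq C(1+\|u\|)^Me^{a\|u\|^2/4}\qquad\mbox{with }a<1.$$
The integral converges, and is holomorphic in $S$, for $\|S\|<2-a$. This region contains all symmetric unitary matrices. Q.E.D.\\
\\
For example, realize $\omega_{1,1}$ on $L^2(\mb R^{2n})$. Up to dilation, the Gaussians in $\Xi_V$ are $\exp(-(1+is)\|x\|^2/2)$ with $s\in\mb R$. Let $e^{\pm\lambda_1},\ldots,e^{\pm\lambda_n}$ be the singular values of $g$. A Gaussian integral gives the matrix coefficient
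$$\prod_i(\cosh^2\lambda_i+s^2\sinh^2\lambda_i)^{-1/2}.$$
So in signature $(p,q)$, the vector $\phi\otimes\phi\otimes\cdots$ has the matrix coefficient
$$\Lambda(g)^p\,\overline{\Lambda(g)}^q\prod_{j=1}^{\min(p,q)}\prod_{i=1}^n(1+s_j^2\tanh^2\lambda_i)^{-1/2}.$$
The case $s_1=s_2=\cdots=0$ gives the function $\Lambda^p\overline\Lambda^q$ of \cite{he}.\\
\\
Theorem \ref{thmD} is an infinite rank counterpart of the last conjecture in \cite{he}, on the analyticity of unitary matrix coefficients on $U(2n)/O(2n)$. In finite rank, such analyticity can fail even for a unitary representation with integral infinitesimal character. Harish-Chandra's spherical function for $SL(2,\mb R)$ has infinitesimal character $0$ and is asymptotic to a multiple of $\lambda e^{-\lambda}$. In the boundary coordinate $\theta$ defined by $\sin\theta=1/\cosh\lambda$, it behaves like $\theta\log(1/\theta)$.\\
\\
We have determined the admissible dual only as a set. We close with a conjecture about its topology.

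\begin{conj}
For each $V$, the bijection of Theorem \ref{thmC} is a homeomorphism, for the Fell topologies, between the admissible representations of signature $V$ and the unitary dual of the Cartan motion group of $U(V)$.
\end{conj}

\end{document}
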